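\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\O{{\cal O}}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\D{{\cal D}}
\def\E{{\cal E}}
\def\G{{\cal G}}
\def\I{{\cal I}}
\def\J{{\cal J}}
\def\K{{\cal K}}
\def\N{{\cal N}}
\def\W{{\cal W}}
\def\g{{\mathfrak g}}
\def\ad{\mathop{\rm ad}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\proof}{{\it Proof.}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{On the Barth map of an algebraic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a net of curves on a projective surface, the members on which a vector bundle behaves exceptionally form a plane curve. We prove that, on every surface and in every rank, a general stable bundle with large second Chern class is determined by this curve, up to the evident symmetries. This holds for any notion of exceptional behaviour of codimension one. For the jumping lines of rank two bundles on the plane it is a theorem of Le Potier and Tikhomirov, whose first case amounts to the degree 54 of the L\"uroth hypersurface. The proof recovers the bundle from the linear syzygies of the tangent space to the image of the Barth map.
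\end{abstract}

\section*{Introduction}

Barth \cite{Bar} attached to a stable rank two bundle on $\P^2$ with Chern classes $(0,n)$ the plane curve of degree $n$ formed by its jumping lines. For $n=4$ one gets the L\"uroth quartics. They fill a hypersurface of degree 54, by a theorem of Morley \cite{Mor} whose proof was reconstructed by Ottaviani and Sernesi \cite{OS}. Since 54 is also the corresponding Donaldson invariant, this says exactly that the general bundle is determined by its curve. Le Potier and Tikhomirov \cite{PT} proved the latter statement for every $n\ge4$.

Jumping curves make sense on any surface, and they underlie Donaldson's polynomials \cite{Dn}. In this paper we prove the Torelli theorem in that generality. Let $S$ be a smooth connected complex projective surface, $L$ an ample line bundle, and $\Lambda\subset|L|$ a net without base points. Let $g$ be the genus of its curves and $\pi:S\to\P^2$ the finite morphism which it defines. Fix $r\ge2$ and a line bundle $Q$, and let $M_n$ be the moduli space of $L$-slope stable vector bundles of rank $r$, determinant $Q$ and $c_2=n$. If $Q\cdot L=r(g-1)$, the smooth curves $C\in\Lambda$ with $H^0(E|_C)\ne0$ fill, for $n\gg0$ and $E\in M_n$ general, an open part of a curve $J(E)$ in the plane $\Lambda$. The \emph{Barth map} is the rational map $b:E\mapsto J(E)$.

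\begin{theorem}\label{T:theta}
Assume that $Q\cdot L=r(g-1)$ and that the covering $\pi$ has no nontrivial automorphism. For $n\gg0$ the Barth map has degree at most two onto its image. A second bundle with the same curve as a general $E$ must be the Serre dual $E^\vee\otimes K_S\otimes L$, twisted by a line bundle which is trivial on the smooth curves of the net. If $r=2$ and $Q=K_S\otimes L$, the Barth map is birational onto its image.
\end{theorem}

The hypothesis on $\pi$ holds for a general net if $L$ is very ample and $L^2\ne2$. Barth's case is $S=\P^2$, $L=\O(1)$, $Q=\O(-2)$.

The cohomological meaning of the word ``jumping'' turns out to be irrelevant. Let $Q$ and $\pi$ be arbitrary, and let $\D$ be \emph{any} divisor in the stack of bundles of rank $r$ and determinant $Q$ on the curves of the net (Definition \ref{D:jump}). Define $J(E)$ by the condition $E|_C\in\D$. The operations
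\begin{equation}\label{E:sym}
E\mapsto\sigma^*E\otimes\eta,\qquad E\mapsto\sigma^*E^\vee\otimes\eta\qquad(\sigma\in{\rm Aut}(S/\P^2),\ \eta\in{\rm Pic}\,S)
\end{equation}
which preserve the determinant $Q$ form a finite group $\Gamma$. It acts on $M_n$ and on the bundles over each curve of the net. Let $\Gamma_\D$ be the subgroup which preserves $\D$. The main result is the following.

\begin{theorem}\label{T:main}
For every surface, net, rank $r\ge2$, determinant and jumping condition $\D$ there is an $n_0$ such that, for $n\ge n_0$, the fibres of the Barth map on a dense open subset of $M_n$ are the orbits of $\Gamma_\D$.
\end{theorem}

Here is the plan of the proof. Two general bundles with the same curve give the same tangent space to the image of $b$. This tangent space is a linear series on $J(E)$, and the group $H^1(\ad E(-L))$ provides linear syzygies for it. The central point (Theorem \ref{T:syz}) is that the number of further linear syzygies is bounded independently of $n$. We prove it by letting the bundle acquire one singular point and taking residues at the nodes of the limit curve. By Beilinson's monad, the syzygies then determine $\pi_*\ad E$ up to a modification along a curve of bounded degree. Finally, each jumping curve $C$ carries a section of $\ad E\otimes K_C$, the conormal vector of $\D$. The modification has to respect these sections, and they generate $\ad E$ outside a finite set. So the modification is an isomorphism.

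We now place this among earlier results. On the plane and in rank two the theorem of \cite{PT} is sharp, whereas our $n_0$ is not explicit. Some bound is necessary, since Barth's original map has degree three for $n=3$. Hulek \cite{Hu} introduced an analogue of the map for odd $c_1$, and Ottaviani \cite{Ot} proved that it is generically finite for symplectic bundles. Hein \cite{He} studied it on surfaces swept out by a linear system of rational curves, Vitter \cite{Vi} for plane conics, and Huh \cite{Huh} on the quadric. We know of no earlier Torelli theorem of this kind for large $c_2$ on a surface other than the plane. The parallel question for bundles on a curve is treated in \cite{BV,HH}.

The passage from the tangent space to the generic Torelli theorem is the variational principle of Hodge theory \cite{Don,CDT}. The degeneration to a sheaf with one singular point is also the inductive step of \cite{PT}. There it is used to examine a whole fibre of $b$, and the induction starts from the L\"uroth case. Here it only serves to bound a dimension, so that neither a first case nor the properness of $b$ is needed.

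\section{Jumping conditions}

We work over $\C$. Let $V\subset H^0(L)$ be the three-dimensional space defining the net, so that $V=H^0(\P^2,\O(1))$. The curve of a point $y\in\Lambda$ is $C_y$, and $U\subset\Lambda$ is the open set of smooth curves. For $x\in S$ the curves through $x$ form a line $\check x\subset\Lambda$.

We write $\ad$ for traceless endomorphisms, $\g=\mathfrak{sl}_r$, and $\langle\ ,\ \rangle$ for the trace form. Every nonzero conjugacy class spans $\g$. The nilpotent matrices of rank one form such a class $\N$, of dimension $2r-2$.

Let $\B\to U$ be the stack whose fibre $\B_y$ classifies the bundles $F$ of rank $r$ on $C_y$ with an isomorphism $\det F\cong Q|_{C_y}$. It is smooth over $U$ with irreducible fibres. The tangent space to $\B_y$ at $F$ is $H^1(\ad F)$.

\begin{definition}\label{D:jump}
A \emph{jumping condition} is a nonempty reduced divisor $\D\subset\B$ with finitely many components, each dominating $U$.
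\end{definition}

We fix one. Let $\D^\circ\subset\D$ be the dense open subset where $\D$ is smooth over $U$. For $F\in\D^\circ_y$ the tangent hyperplane to $\D_y$ is the kernel of a nonzero element
\[
\varphi\in H^1(\ad F)^\vee=H^0(\ad F\otimes K_{C_y}),
\]
defined up to a factor. We call $\varphi$ the \emph{normal field} of $F$.

Let $t$ be a local coordinate at $x\in C_y$, trivialize $F$ near $x$, and write $\varphi=\varphi(t)\,dt$. For $N\in\N$ the \emph{Hecke modification} $F(N)$ is the bundle which equals $F$ away from $x$ and has the stalk $(1+N/t)\O^r$ at $x$. By the residue description of Serre duality, with a suitable choice of sign,
\begin{equation}\label{E:hecke}
\varphi\Big(\frac{d}{dc}\Big|_{c=0}F(cN)\Big)=\langle\varphi(x),N\rangle .
\end{equation}

\begin{lemma}\label{L:curve}
Let $y\in U$, $x\in C_y$, and let $\D_1$ be a component of $\D^\circ_y$.
\begin{itemize}
\item[(i)] For a general $F\in\D_1$ we have $\varphi(x)\ne0$.
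\item[(ii)] A general bundle $F'$ of rank $r$ and determinant $Q|_{C_y}(-x)$ is contained, with quotient $\C_x$, in some $F\in\D_1$.
\end{itemize}
\end{lemma}

\proof
(i) The Lie algebra $\g((t))$ acts by vector fields on the scheme of bundles with a formal trivialization at $x$, by changing the gluing \cite[Chapter 18]{FB}. The value of $\varphi$ on the vector field of $\xi$ is the residue of $\langle\varphi,\xi\rangle$. If $\varphi(x)=0$ everywhere on $\D_1$, the fields coming from $t^{-1}\g$ are tangent to the preimage of $\D_1$. So are their iterated brackets, which span $t^{-j}\g$ for all $j\ge1$. Then all the Taylor coefficients of $\varphi$ vanish, which is absurd.

(ii) Choose $F\in\D_1$ and $N\in\N$ with $\langle\varphi(x),N\rangle\ne0$. Let $F'\subset F$ consist of the sections whose value at $x$ is killed by $N$. The bundles containing $F'$ with quotient $\C_x$ form a $\P^{r-1}$, which contains all $F(cN)$. By (\ref{E:hecke}) it meets $\D_1$ transversally at $F$. The intersection therefore persists when $F'$ is deformed, and the stack of the bundles $F'$ is irreducible. \qed

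\section{The Barth map}

We will use the following result of Gieseker--Li \cite{GL} and O'Grady \cite{OG}; see also \cite[Chapters 5 and 9]{HL}.

\begin{theorem}\label{T:known}
For $n\gg0$ the space $M_n$ is nonempty and irreducible. Given a line bundle $P$, for $n\gg0$ the general $E\in M_n$ satisfies $H^0(\ad E\otimes P)=0$.
\end{theorem}

\emph{From now on $n$ is large and $E\in M_n$ is general.} A number is called \emph{bounded} if it has a bound independent of $n$ and $E$. By Theorem \ref{T:known} and Serre duality we may assume that
\begin{equation}\label{E:van}
H^0(\ad E(jL))=H^2(\ad E(jL))=0
\end{equation}
for $j$ in any bounded range. Let $M^\circ\subset M_n$ be the open set where this holds in the range under consideration. It is smooth, with tangent space $T=H^1(\ad E)$, and it carries universal bundles locally. Riemann--Roch gives
\begin{equation}\label{E:rr}
h^1(\ad E(jL))=2rn+(\hbox{a constant depending on }j).
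\end{equation}

Let $y_1,\dots,y_k\in U$ be distinct, with $k$ bounded, and put $C_i=C_{y_i}$. The map $\O_S\to\bigoplus\O_{C_i}$ has kernel $\O_S(-kL)$ and a cokernel of finite length. Hence, by (\ref{E:van}),
\begin{equation}\label{E:res}
H^1(\ad E(jL))\longrightarrow\bigoplus_{i=1}^kH^1(\ad E(jL)|_{C_i})\quad\hbox{is surjective.}
\end{equation}
In particular the restriction map $M^\circ\times U\to\B$ is smooth. So the preimage of $\D$ is a reduced divisor, and the preimage of $\D^\circ$ is smooth and dense in it. By generic smoothness
\[
J^\circ(E)=\{y\in U:E|_{C_y}\in\D^\circ\}
\]
is a smooth curve, cut out transversally and dense in $\{y\in U:E|_{C_y}\in\D\}$. Its closure in $\Lambda$ is $J(E)$. Let $d_n$ be its degree; we will see that $d_n>0$. This defines the Barth map
\[
b:M_n\dashrightarrow|\O_\Lambda(d_n)| .
\]

Fix an equation of $J=J(E)$. The differential of $b$ is then a linear map $db:T\to H^0(\O_J(d_n))$. Let $s\in V$ represent a point $y\in J^\circ(E)$. The linear form $\delta\mapsto db(\delta)(s)$ on $T$ defines the tangent hyperplane to the preimage of $\D_y$. So the normal field $\varphi_s$ of $E|_{C_y}$ can be scaled in such a way that
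\begin{equation}\label{E:db}
db(\delta)(s)=\varphi_s(\delta|_{C_y})\qquad(\delta\in T).
\end{equation}
We write $\varphi_y$ when the scale does not matter.

We also need a framed version of (\ref{E:res}). A \emph{framing} of $E$ at $x$ is a trivialization of $E$ modulo ${\mathfrak m}_x^2$, compatible with a fixed local generator of $Q$. For $y\in U\cap\check x$ it trivializes $E|_{C_y}$ over the divisor $2x$. Let $\widehat\D_y$ be the stack of the bundles in $\D^\circ_y$ with such a trivialization.

\begin{lemma}\label{L:indep}
Let $k\ge2$ be bounded, $x\in S$, and $y_1,\dots,y_k\in U\cap\check x$ distinct. The bundles of $M^\circ$ whose restrictions to all $C_i$ lie in $\D^\circ$ form a smooth locus of pure codimension $k$. The space of these bundles with a framing at $x$ maps smoothly to $\widehat\D_{y_1}\times\dots\times\widehat\D_{y_k}$.
\end{lemma}

\proof
On the space of all framed bundles, restriction to the curves $C_i$ has the differential
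\[
H^1(\ad E\otimes{\mathfrak m}_x^2)\longrightarrow\bigoplus_iH^1(\ad E|_{C_i}(-2x)).
\]
This is surjective, because ${\mathfrak m}_x^2\to\bigoplus\O_{C_i}(-2x)$ again has kernel $\O_S(-kL)$ and a cokernel of finite length. Both assertions follow by base change. \qed

\section{Sheaves with one singular point}\label{S:boundary}

Write a basis of $V$ as $1,u,v$, so that $u,v$ are affine coordinates on $\P^2$. The point $y=(p,q)$ of $\Lambda$ will be the curve with equation
\[
s_y=q+pu-v .
\]
Take a general $E\in M_n$, a general $x_0\in S$, and a general quotient $\lambda_0:E\to\C_{x_0}$. Then $u,v$ are local coordinates at $x_0$. The kernel $E_o$ of $\lambda_0$ is a slope stable sheaf with determinant $Q$ and $c_2=n+1$. A traceless homomorphism $E_o\to E_o\otimes K_S$ extends to $E$, and so it is zero. Hence the moduli space of stable sheaves is smooth at $E_o$, of dimension $\dim M_n+2r$. Let $(B,o)$ be a small analytic neighbourhood of this point, and $\E$ the universal sheaf on $B\times S$.

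\begin{lemma}\label{L:chart}
There are coordinates $(e,x,\lambda,\tau)$ on $B$, with $e\in M_n$, $x=(\alpha,\beta)\in S$, $\lambda\in\P^{r-1}$ and $\tau=(\tau_2,\dots,\tau_r)\in\C^{r-1}$, such that:
\begin{itemize}
\item[(i)] near $(o,x_0)$ the sheaf $\E$ has generators $a_0,\dots,a_r$ with the single relation
\[
(u-\alpha)a_0+(v-\beta)a_1+\tau_2a_2+\dots+\tau_ra_r=0;
\]
\item[(ii)] the point $(e,x,\lambda,0)$ is the kernel of the quotient $\lambda:E_e\to\C_x$, where $E_e$ is the bundle corresponding to $e$. The points with $\tau\ne0$ belong to $M_{n+1}$.
\end{itemize}
\end{lemma}

\proof
Near $x_0$ we have $E_o\cong{\mathfrak m}_{x_0}\oplus\O^{r-1}$, which has $r+1$ generators and one relation. By flatness this presentation lifts to $\E$. The first two coefficients of the relation generate the ideal of the graph of a map $x:B\to S$. After a change of generators they are $u-\alpha$ and $v-\beta$, and the other coefficients are replaced by their values on the graph. This gives (i).

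Let $B_0$ be the analytic subspace $\tau=0$. Over $B_0$ the sheaf is locally ${\mathfrak m}_x\oplus\O^{r-1}$, so it is a family of kernels as in (ii). Thus the inclusion $B_0\subset B$ factors through the manifold of triples $(e,x,\lambda)$, whose dimension is $\dim B-(r-1)$. It follows that $d\tau_2,\dots,d\tau_r$ are independent and that $(e,x,\lambda)$ are coordinates on $B_0$. Extend $e$ and $\lambda$ to $B$ in any way. \qed

For $\tau=0$ the bundle $E_e$ has a local basis $a,a_2,\dots,a_r$, where $a_1=(u-\alpha)a$ and $a_0=-(v-\beta)a$. For $\mu\in\C^{r-1}$ let
\[
N(e,x,\lambda,\mu)\in(\ad E_e)_x
\]
send $a$ to $\sum\mu_ia_i$ and kill $a_2,\dots,a_r$. For fixed $e,x$ and $\mu\neq0$, the pair $(\lambda,\mu)$ is a system of local coordinates on the variety of nilpotent endomorphisms of rank one.

Now let $y_0\in U\cap\check x_0$ lie in the chart $(p,q)$. We work near $(o,y_0)\in B\times U$ and put
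\[
z=s_y(x)=q+p\alpha-\beta .
\]
The restrictions of $\E$ to the curves $C_y$ are locally free except over the submanifold $z=\tau=0$.

\begin{lemma}\label{L:blow}
The locally free restrictions extend to a family of vector bundles over the blow-up of $z=\tau=0$. The exceptional fibre over $(e,x,\lambda,0,y)$ parametrizes the bundles which contain $F'=\ker(\lambda:E_e|_{C_y}\to\C_x)$ with quotient $\C_x$. In the chart $\tau=z\mu$ the bundle is $E_e|_{C_y}$ if $\mu=0$, and it is the Hecke modification of $E_e|_{C_y}$ by $N(e,x,\lambda,\mu)$ if $z=0$.
\end{lemma}

\proof
On $C_y$ use the coordinate $t=u-\alpha$. Then $v-\beta=pt+z$, and the relation becomes
\[
t\,(a_0+pa_1)+za_1+\tau_2a_2+\dots+\tau_ra_r=0 .
\]
So $a_1,\dots,a_r$ are a basis away from $t=0$. If $(z,\tau)\ne0$, the restriction is generated at $t=0$ by these sections and by $t^{-1}(za_1+\sum\tau_ia_i)$. This lattice depends only on the point $[z:\tau]\in\P^{r-1}$, and so it defines the extension. For $z=\tau=0$ the sections $a_1=ta,a_2,\dots,a_r$ are a basis of $F'$. In the chart $\tau=z\mu$ the lattice has the basis $t^{-1}(a_1+\sum\mu_ia_i),a_2,\dots,a_r$. When $z\mu=0$ its first element is $a+t^{-1}\sum\mu_ia_i$, which gives the last assertion. \qed

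For an effective divisor $J$ in $\Lambda$ put $m(J)=\min_{y\in\Lambda}(\deg J-{\rm mult}_yJ)$. Let $m_n=m(J(E))$ for a general $E\in M_n$.

\begin{prop}\label{P:grow}
The numbers $d_n$ and $m_n$ tend to infinity with $n$.
\end{prop}

\proof
Let $\J\subset B\times U$ be the closure of the set of points where the restriction is locally free and lies in $\D$. Let $y$ be a general point of $\check x_0$ or of a component of $J(E)$. We claim that, near $(o,y)$, the set $\J$ is a hypersurface which passes through $(o,y)$ and does not contain $\{o\}\times U$.

This is clear if $y\notin\check x_0$. Let $y\in\check x_0$. Since restriction is smooth and our data are general, $E|_{C_y}\notin\D$ and the bundle $F'$ of Lemma \ref{L:blow} is general. By Lemma \ref{L:curve}(ii) the preimage of $\D$ in the blow-up meets the fibre over $(o,y)$. It does not contain the exceptional divisor, because it misses the point $\mu=0$ of that fibre. Its image under the proper blow-down is therefore the hypersurface $\J$, and the claim follows.

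Take general points of $B$ tending to $o$ whose jumping curves converge to a divisor $J_\infty$, of degree $d_{n+1}$. By the claim $J_\infty\ge J(E)+\check x_0$. The line $\check x_0$ is transversal to $J(E)$. The function $m$ is lower semicontinuous, and it does not decrease when the divisor is enlarged. Hence
\[
d_{n+1}\ge d_n+1,\qquad m_{n+1}\ge m(J(E)+\check x_0)\ge\min(m_n+1,\ d_n-1).
\]
\qed

\section{The normal fields}

We can now show that the normal fields of the jumping curves through a point are in general position.

\begin{prop}\label{P:span}
Let $n\gg0$ and let $E\in M_n$ be general.
\begin{itemize}
\item[(i)] Let $\Sigma\subset\Lambda$ be any finite set. For all but finitely many $x\in S$, the values $\varphi_y(x)$ with $y\in(J^\circ(E)\cap\check x)\setminus\Sigma$ span $(\ad E)_x$.
\item[(ii)] Let $x\in S$ be general. There are a trivialization of $E$ near $x$ and distinct points $(p_i,q_i)\in J^\circ(E)\cap\check x$, $1\le i\le8r$, whose normal fields $\varphi_i(u)\,du$ have the following property. For a general $N\in\N$ all the numbers $\langle\varphi_i(x),N\rangle$ are nonzero, and the linear equations
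\begin{equation}\label{E:system}
\langle\varphi_i(x),N_0+p_iN_1\rangle+\kappa\,\langle\varphi_i'(x),N\rangle=0\qquad(1\le i\le8r)
\end{equation}
in $(N_0,N_1,\kappa)\in T_N\N\oplus T_N\N\oplus\C$ have only the zero solution.
\end{itemize}
\end{prop}

\proof
Let $X_k$ be the variety of the tuples $(x,y_1,\dots,y_k)$ with distinct $y_i\in U\cap\check x$. Let $I_k\subset M^\circ\times X_k$ be the locus where all $k$ restrictions lie in $\D^\circ$. It is smooth over $X_k$, of pure dimension $\dim M_n+2$, and its fibres are described by Lemma \ref{L:indep}. Every component of $\widehat\D_y$ is stable under changes of trivialization. So, by Lemma \ref{L:curve}(i), the values $\varphi(x)$ on such a component span $\g$.

(i) Take $k=r^2$. For a fixed $\xi\ne0$ in $\g$, the conditions $\langle\varphi_{y_i}(x),\xi\rangle=0$ define a subset of codimension at least $k$ in $\prod\widehat\D_{y_i}$. Let $\xi$ vary in $\P(\g)$, which has dimension $r^2-2$. We see that the values $\varphi_{y_i}(x)$ span $\g$ outside a subset of codimension two in $I_k$. For a general $E$ this subset involves only finitely many points $x$.

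It remains to find $k$ points on $\check x$. Enlarge $\Sigma$ so that it contains $J(E)\setminus J^\circ(E)$. With finitely many exceptions, a line which misses $\Sigma$ meets the reduced curve $J(E)$ in at least $d_n-2$ points. With finitely many exceptions, a line through a point of $\Sigma$ meets $J(E)\setminus\Sigma$ in at least $m_n$ points. We conclude by Proposition \ref{P:grow}.

(ii) Take $k=8r$ and fix $N\in\N$. Fix a general point of $X_k$ and a component of each $\widehat\D_{y_i}$. We first show that a given nonzero triple $(N_0,N_1,\kappa)$ satisfies the $i$-th equation identically on the $i$-th component for at most one $i$.

If $\kappa=0$, this holds because $N_0+p_iN_1=0$ for at most one $i$. Suppose $\kappa\ne0$. Changing the trivialization by $1+t\xi$ fixes $\varphi_i(x)$ and adds $[\xi,\varphi_i(x)]$ to $\varphi_i'(x)$. So it adds $\kappa\langle\xi,[\varphi_i(x),N]\rangle$ to the left side of (\ref{E:system}), and this is not identically zero.

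Now choose points in the components, two indices at a time. As long as the space of solutions is nonzero, each pair can be chosen so as to lower its dimension. There are $4r-3$ unknowns, so we reach zero. Thus the required open conditions hold on a dense subset of $\prod\widehat\D_{y_i}$. By Lemma \ref{L:indep} they hold, with some framing, on a dense subset of $I_k$. Since $d_n\ge k$, the variety $I_k$ dominates $M_n\times S$. Finally, the conditions are also open in $N$. \qed

\section{Linear syzygies}

Think of an element $\delta\in\Hom(V,T)$ as a tangent vector which depends linearly on the curve of the net. The space of \emph{linear syzygies} of $E$ is
\[
Z(E)=\{\delta\in\Hom(V,T):\ db(\delta(s))(s)=0\hbox{ for all }[s]\in J(E)\}.
\]
By (\ref{E:db}) the condition says that, for each $[s]\in J^\circ(E)$, the curve $s=0$ remains a jumping curve to first order when $E$ moves in the direction $\delta(s)$.

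Put $T_{-1}=H^1(\ad E(-L))$. Multiplication gives a map $T_{-1}\to\Hom(V,T)$. It is injective by the Euler sequence, because $H^0(\ad E(L))=0$. Its image lies in $Z(E)$, because a multiple of $s$ restricts to zero on the curve $s=0$. We regard $T_{-1}$ as a subspace of $Z(E)$.

\begin{theorem}\label{T:syz}
The dimension of $Z(E)/T_{-1}$ is bounded.
\end{theorem}

\proof
Let $z_n=\dim Z(E)$ for a general $E\in M_n$. In view of (\ref{E:rr}) it suffices to prove that, for $n\gg0$,
\begin{equation}\label{E:step}
z_{n+1}\le z_n+2r .
\end{equation}
We keep the notation of \S\ref{S:boundary}. Choose a general $\tau_0\in\C^{r-1}$, so that $N=N(E,x_0,\lambda_0,\tau_0)$ is a general nilpotent of rank one. Take a sequence of general points of $B$ tending to $o$, with
\[
\tau=\varepsilon\tau',\qquad\varepsilon\to0,\qquad\tau'\to\tau_0 .
\]
At each of these points use $(e,x,\lambda,\tau')$ as coordinates, with $\varepsilon$ held constant. This identifies all the tangent spaces with a single vector space. After passing to a subsequence, the spaces of linear syzygies converge to a space $Z_\infty$ of dimension $z_{n+1}$. We write its elements as $\delta=(\delta_e,\delta_x,\delta_N)$, where $\delta_N$ is the component along $(\lambda,\tau')$.

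\medskip\noindent
\emph{Step 1: the component $\delta_e$ belongs to $Z(E)$.}
Let $y\in J^\circ(E)\setminus\check x_0$. Near $(o,y)$ the restrictions are locally free. So the jumping locus has a holomorphic equation $h$, which for $\tau=0$ reduces to an equation $h_1(e,y)$ of $J(E_e)$. The point $y$ is a limit of points of the jumping curves of our sequence. The derivatives of $h$ in $x$, $\lambda$ and $\tau'$ are $O(\varepsilon)$. Hence the syzygy condition gives, in the limit, $\delta_e(s)h_1=0$ at $y=[s]$.

\medskip
Let $Z_0\subset Z_\infty$ be the subspace defined by
\[
\delta_e=0,\qquad\delta_x(1)=0,\qquad\delta_N(1)=0,
\]
where $1$ is the first basis vector of $V$. By Step 1 its codimension is at most $z_n+2+(2r-2)$. So (\ref{E:step}) will follow from $Z_0=0$.

\medskip\noindent
\emph{Step 2: the jumping curve near a node.}
Let $y_i=(p_i,q_i)$ be one of the points of Proposition \ref{P:span}(ii) for $x=x_0$. Let $w=h_1(e,y)$ be a local equation of $J(E_e)$ there. Since $\check x_0$ is transversal to $J(E)$, the functions $z,w$ are coordinates on $\Lambda$ near $y_i$, depending on the parameters $e$ and $x$.

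In the chart $\tau=z\mu$ of Lemma \ref{L:blow}, near $\mu=0$, the preimage of $\D$ has a holomorphic equation which reduces to $w$ for $\mu=0$. Solving for $w$ we can write it as
\[
w+\omega(e,x,\lambda,\mu,z)+O(|\mu|^2)=0,
\]
with $\omega$ holomorphic and linear in $\mu$. Take $e=E$ and $x\in C_{y_i}$. Then $z=w=0$ is the point $y_i$, and varying $\mu$ performs a Hecke modification on $C_{y_i}$. Scale $\varphi_i$ so that it induces the derivative of $w$ in $e$; this scale does not depend on $x$ or $\lambda$. Then (\ref{E:hecke}) gives
\begin{equation}\label{E:omega}
\omega(E,x,\lambda,\mu,0)=\langle\varphi_i(x),N(E,x,\lambda,\mu)\rangle\qquad(x\in C_{y_i}).
\end{equation}
Now let $z$ run over a fixed small circle around $0$, and substitute $\mu=\varepsilon\tau'/z$. We obtain a loop in the jumping curve of each bundle of our sequence. Near this loop the jumping locus has the equation
\begin{equation}\label{E:loop}
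w+\frac{\varepsilon\,\omega}{z}+O(\varepsilon^2)=0,\qquad\omega=\omega(e,x,\lambda,\tau',z).
\end{equation}
The error term and its first derivatives are uniformly $O(\varepsilon^2)$.

\medskip\noindent
\emph{Step 3: residues.}
Let $\delta$ be a linear syzygy of one of the bundles of the sequence. Differentiate along $\delta(s_y)$, keeping $y$ fixed. Write $\dot w$ and $\dot z$ for the derivatives of $w$ and $z$, and $\dot\omega$ for the derivative of $\omega$ with its last argument $z$ held constant. These three functions are holomorphic on a fixed bidisc in $(z,w)$. The derivative of (\ref{E:loop}) vanishes on the loop. Substituting there $w=-\varepsilon\omega/z+O(\varepsilon^2)$, we get
\[
\dot w(z,0)+\varepsilon\,\Xi(z)+O(\varepsilon^2)=0,
\]
where
\[
\Xi(z)=\left[\frac{\dot\omega-\omega\,\partial_w\dot w+\dot z\,\partial_z\omega}{z}-\frac{\dot z\,\omega}{z^2}\right]_{w=0}.
\]
The term $\dot w(z,0)$ is holomorphic in the disc. Multiply by $1$ or by $z$, integrate over the circle, divide by $\varepsilon$ and pass to the limit. We find that \emph{for every $\delta\in Z_\infty$ the function $\Xi$ has no pole at $z=0$}.

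\medskip\noindent
\emph{Step 4: $Z_0=0$.}
Let $\delta\in Z_0$. Then $\dot w=0$, and $\delta(s_y)=p\,\delta(u)-\delta(v)$ is an affine function of $p$ alone. Write $\delta_x(s_y)=(\dot\alpha,\dot\beta)$. Then $\dot z=p\dot\alpha-\dot\beta$ is a polynomial in $p$ of degree at most two.

At $y_i$ we have $\omega=\langle\varphi_i(x_0),N\rangle\ne0$. Since $\Xi$ has no double pole, $\dot z$ vanishes at $p=p_i$. This holds for all $i$, so $\dot z=0$ identically. Therefore
\[
(\dot\alpha,\dot\beta)=\kappa\,(1,p)
\]
for a constant $\kappa$. In particular $\delta_x(s_{y_i})$ is tangent to $C_{y_i}$.

Now $\Xi=\dot\omega/z$, so $\dot\omega$ vanishes at $y_i$. By the tangency we may compute it from (\ref{E:omega}). In the trivialization of Proposition \ref{P:span}(ii), the derivative of the matrix $N(E,x,\lambda,\tau')$ along $\delta(s_y)$ has the form $N_0+pN_1$, with $N_0,N_1\in T_N\N$. The equations $\dot\omega(y_i)=0$ are then exactly the equations (\ref{E:system}). Hence $\kappa=0$ and $N_0=N_1=0$. So $\delta_x=0$, and then $\delta_N=0$ because $(\lambda,\tau')$ are coordinates on $\N$. \qed

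\begin{corollary}\label{C:ker}
The dimension of the kernel of $db$ is bounded.
\end{corollary}

\proof
Let $k$ be this dimension and $c=\dim Z(E)/T_{-1}$. The space $\Hom(V,\ker db)$ lies in $Z(E)$, so it meets $T_{-1}$ in a subspace of dimension at least $3k-c$. Multiplication by a general $s\in V$ maps this subspace to $\ker db$. Its kernel on $T_{-1}$ is $H^0(\ad E|_C)$, where $C$ is the curve $s=0$. The dimension $h$ of this space is the generic value of $h^0(\ad F)$ on $\B$. So $3k-c\le k+h$. \qed

\section{Twisted endomorphisms}

Put $\A=\pi_*\ad E$. This is a vector bundle on $\P^2$. Its generic fibre is a vector space over $\C(S)$, and we show that this structure can be read off from $\A$.

Let $\hat\pi:\hat S\to\P^2$ be the normalization of $\P^2$ in a Galois closure of $\C(S)$. Let $\ell=\deg\pi$, and let $f_1,\dots,f_\ell:\hat S\to S$ be the morphisms over $\P^2$. A representation $\rho$ of ${\rm PGL}_r^{\,\ell}$, applied to $f_1^*E,\dots,f_\ell^*E$, gives a bundle $\rho(E)$ on $\hat S$.

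\begin{lemma}\label{L:nosec}
Fix an integer $j$ and a representation $\rho$ without nonzero invariants. For $n\gg0$ and $E$ general, $H^0(\hat S,\rho(E)\otimes\hat\pi^*\O(j))=0$.
\end{lemma}

\proof
Put $\W=\hat\pi_*\rho(E)\otimes\O(j)$. Its restriction to a line of $\P^2$ depends only on the restriction of $E$ to the corresponding curve of the net. Since restriction is dominant, the number $h$ of its sections on a general line does not depend on $n$. Put $k=2h+2$.

Suppose that $\W$ has a section $\theta\ne0$. The infinitesimal action on $\theta$ is a homomorphism $\Phi:\A\to\W$. At a general point of $\hat S$ the fibre of $\hat\pi^*\A$ is $\g^\ell$, and the value of $\theta$ is not invariant. Hence $\Phi\ne0$. Since $E$ is general, $\theta$ extends to every first order deformation of $E$. This means that $\Phi$ induces the zero map on $H^1$.

Let $Y\subset\P^2$ be a union of $k$ general lines. The map $H^1(\A)\to H^1(\A|_Y)$ is surjective by (\ref{E:van}). So $\Phi$ also induces the zero map $H^1(\A|_Y)\to H^1(\W|_Y)$. By the normalization sequence of $Y$, the space $\bigoplus\Phi(\A_P)$, summed over the nodes $P$ of $Y$, lies in the kernel of
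\[
\bigoplus_P\W_P\longrightarrow H^1(\W|_Y).
\]
This kernel comes from the sections on the $k$ lines, so its dimension is at most $kh$. Thus $\binom k2\le kh$, contrary to the choice of $k$. \qed

\begin{prop}\label{P:end}
Fix an integer $j$. For $n\gg0$ and $E$ general:
\begin{itemize}
\item[(i)] every homomorphism $\A\to\A(j)$ is the multiplication by a rational section of $L^j$;
\item[(ii)] every homomorphism $\bigwedge^2\ad E\to\ad E$ is a constant multiple of the bracket.
\end{itemize}
\end{prop}

\proof
(i) The natural map $\hat\pi^*\A\to\bigoplus f_i^*\ad E$ is generically an isomorphism. Its cokernel is killed by a nonzero form which depends only on $\pi$, because $\ad E$ is trivial near each fibre of $\pi$. So our homomorphism gives a section of ${\cal E}nd(\bigoplus f_i^*\ad E)$ with a bounded twist. By Lemma \ref{L:nosec} this section takes its values in the invariant part of ${\rm End}(\g^\ell)$. In other words, it acts by a scalar on each summand. So the homomorphism is linear over $\C(S)$, and scalar.

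(ii) The invariant part of $\Hom(\bigwedge^2\g,\g)$ is spanned by the bracket. Apply Lemma \ref{L:nosec} to its complement. \qed

\section{Recovering the bundle}\label{S:recover}

Shrink $M_n$ to a dense open set on which the preceding results hold, and on which $b$ is a submersion onto a smooth open part of its image. Let $E$ and $E'$ be two points of this set with
\[
J(E)=J(E')=J .
\]
We mark with a prime the objects attached to $E'$. The two differentials of $b$ have the same image $\overline T\subset H^0(\O_J(d_n))$. The constants below do not depend on $n$, so we may assume (\ref{E:van}) and Proposition \ref{P:end} for all the twists which occur.

\begin{prop}\label{P:psi}
There are a nonzero form $G$ on $\P^2$ of bounded degree $d$, and an isomorphism $\psi$ between the generic fibres of $\A$ and $\A'$, such that:
\begin{itemize}
\item[(i)] $G\psi:\A(-d)\to\A'$ and $G\psi^{-1}:\A'(-d)\to\A$ are regular;
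\item[(ii)] $db(G\delta)=db'(G\psi\,\delta)$ for all $\delta$ in a subspace $W\subset H^1(\A(-d))$ of bounded codimension.
\end{itemize}
\end{prop}

\proof
Choose splittings $\overline T\subset T$ and $\overline T\subset T'$ of the two differentials. By the definition of linear syzygies,
\[
\overline Z:=Z(E)\cap\Hom(V,\overline T)=Z(E')\cap\Hom(V,\overline T).
\]
Let $R\subset\overline Z$ consist of the elements which belong both to $T_{-1}$ and to $T'_{-1}$. By Theorem \ref{T:syz} and Corollary \ref{C:ker}, $R$ has bounded codimension in $Z(E)$ and in $Z(E')$. Hence it has bounded codimension in $T_{-1}$ and in $T'_{-1}$.

By (\ref{E:van}) and Beilinson's theorem \cite[II.3.1]{OSS} there are exact sequences
\[
0\to\K\to T_{-1}\otimes\Omega^1(1)\to T\otimes\O\to0,\qquad
0\to{\cal F}\to\K\to\A\to0,
\]
where ${\cal F}$ is a sum of copies of $\O(-1)$. The map to $T\otimes\O$ is given by the inclusion $\Omega^1(1)\subset V\otimes\O$ and the multiplication $T_{-1}\otimes V\to T$. With a suitable sign convention, the composite $T\to H^1(\K)\to H^1(\A)=T$ is the identity. The same holds for $E'$.

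Let $\K_0$ be the kernel of $R\otimes\Omega^1(1)\to\overline T\otimes\O$. It is a subsheaf of both $\K$ and $\K'$. Inside $\K$ it is the kernel of the map to
\[
\G=(T_{-1}/R)\otimes\Omega^1(1),
\]
a sheaf of bounded rank. Let ${\cal R}$ and $\overline\G$ be the kernel and the cokernel of ${\cal F}\to\G$. We get an exact sequence
\[
0\to{\cal R}\to\K_0\to\A\to\overline\G .
\]
Apart from summands $\O(-1)$ of ${\cal R}$, the two outer terms are determined by a subspace of $H^0(\G(1))$. So they belong to bounded families of sheaves. Hence there is a bounded $j\ge1$ with the following properties:
\begin{itemize}
\item ${\cal R}(j)$ is globally generated, and $h^2({\cal R})\le j$;
\item the torsion of $\overline\G$ is killed by a nonzero form of degree $j$;
\item $\overline\G$ modulo torsion embeds in a sum of copies of $\O(j)$.
\end{itemize}
We take the same $j$ for $E'$.

Since $H^0(\A'(j))=0$, the sheaf ${\cal R}$ maps to zero in $\A'$. So ${\cal R}\subset{\cal R}'$, and by symmetry ${\cal R}={\cal R}'$. Therefore $\I=\K_0/{\cal R}$ is a subsheaf of both $\A$ and $\A'$. Next, $\Hom(\A,\O(j))$ is dual to $H^2(\A(-j-3))=0$. So $\A/\I$ lies in the torsion of $\overline\G$, and the same is true for $E'$. Thus a nonzero form $G$ of degree $d=2j$ kills both $\A/\I$ and $\A'/\I$. The identity of $\I$ defines $\psi$, and (i) holds.

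Since $H^1(\Omega^1(1))=0$, every class in $H^1(\K_0)$ is the coboundary of an element of $\overline T$. Its images in $T$ and $T'$ are the two lifts of this element, so they have the same image under $db$ and $db'$. Let $W$ consist of those $\delta$ for which $G\delta\in H^1(\I)$ comes from $H^1(\K_0)$. Then (ii) holds, and the codimension of $W$ is at most $h^2({\cal R})$. \qed

\begin{prop}\label{P:iso}
There is an automorphism $\sigma$ of $S$ over $\P^2$ such that $\ad E$ and $\sigma^*\ad E'$ are isomorphic as bundles of Lie algebras.
\end{prop}

\proof
Fix $j$ with $L^j$ very ample. For $a\in H^0(L^j)$ the composite $(G\psi^{-1})\,a\,(G\psi)$ is a homomorphism $\A\to\A(j+2d)$. By Proposition \ref{P:end}(i) it is a multiplication. So conjugation by $\psi$ maps the field $\C(S)$, acting on $\A'$, into the field $\C(S)$, acting on $\A$. This is an automorphism of $\C(S)$ over $\C(\P^2)$. Since $S$ is the normalization of $\P^2$ in $\C(S)$, it comes from an automorphism of $S$. Thus, for a suitable $\sigma$, we can regard $\psi$ as a rational isomorphism on $S$,
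\[
\psi:\ad E\dashrightarrow\sigma^*\ad E',
\]
with $G\psi$ regular. The automorphism $\sigma$ preserves every curve of the net. Let $\tilde\varphi_s$ be the pullback by $\sigma$ of the normal field of $E'$, scaled as in (\ref{E:db}).

For $y=[s]\in J^\circ(E)\cap J^\circ(E')$ consider the section
\[
G\,(\varphi_s-\psi^t\tilde\varphi_s)\in H^0(\ad E(dL)|_{C_y}\otimes K_{C_y})=H^1(\ad E(-dL)|_{C_y})^\vee,
\]
where the transpose is taken with respect to the trace forms. By (\ref{E:db}) and Proposition \ref{P:psi}(ii), the linear form which it defines on $H^1(\ad E(-dL))$ vanishes on $W$. Suppose that these sections were nonzero for $k$ points $y$, with $k={\rm codim}\,W+1$. By (\ref{E:res}) we would obtain $k$ independent linear forms vanishing on $W$, which is impossible. Hence there is a finite set $\Sigma$ such that
\begin{equation}\label{E:match}
\varphi_s=\psi^t\tilde\varphi_s\quad\hbox{on }C_y,\qquad y=[s]\in J\setminus\Sigma .
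\end{equation}

Suppose that $\psi$ has a pole of order $k>0$ along a curve $D\subset S$, with local equation $f$. At a general point $x\in D$ the map $f^k\psi^t$ is regular and nonzero. Multiply (\ref{E:match}) by $f^k$ and evaluate at $x$. We find that $(f^k\psi^t)(x)$ kills $\tilde\varphi_s(x)$ for all $[s]\in(J\cap\check x)\setminus\Sigma$. This contradicts Proposition \ref{P:span}(i) for $E'$. So $\psi$ is regular in codimension one, and hence everywhere. The same argument applies to $\psi^{-1}$.

Thus $\psi$ is an isomorphism of vector bundles. By Proposition \ref{P:end}(ii) it pulls the bracket back to a nonzero constant multiple of the bracket. A multiple of $\psi$ is then an isomorphism of Lie algebras. \qed

\noindent
{\it Proof of Theorem \ref{T:main}.}
Every automorphism of $\g$ is inner, or becomes inner after composition with $\xi\mapsto-\xi^t$. Since $S$ is connected, Proposition \ref{P:iso} shows that the projective bundle of $\sigma^*E'$ is that of $E$ or that of $E^\vee$. So $E'=\gamma E$ for an operation $\gamma$ as in (\ref{E:sym}). Both bundles have determinant $Q$, so $\gamma\in\Gamma$.

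If $\gamma\in\Gamma_\D$, then clearly $J(\gamma E)=J(E)$. Otherwise one of the conditions $\D$ and $\gamma^{-1}\D$ has a component $\D_1$ which is not contained in the other. By Proposition \ref{P:grow}, applied to $\D_1$, this component defines a nonempty jumping curve for a general $E$. That curve meets the jumping curve of the other condition in a finite set, because restriction is smooth. So $J(\gamma E)\ne J(E)$ for a general $E$. As $\Gamma$ is finite, the theorem holds on a smaller $\Gamma$-invariant dense open set. \qed

\begin{remark}\rm
Propositions \ref{P:psi} and \ref{P:iso} do not use the fact that $E$ and $E'$ belong to the same moduli problem. Take two coverings of the same plane, each with its own rank, determinant and jumping condition, and let both second Chern classes be large. If the closures of the images of the two Barth maps coincide, the same proof shows that the coverings are isomorphic and that the ranks are equal.
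\end{remark}

\section{Theta divisors and Donaldson numbers}

Assume now that $Q\cdot L=r(g-1)$, and let $\D$ be the reduced locus $H^0(F)\ne0$. It is the zero set of a determinant. Direct sums of line bundles show that it is nonempty and contains no fibre of $\B$. So it is a jumping condition. We have to find its symmetries.

\begin{lemma}\label{L:twist}
Let $C=C_y$ be a smooth curve of the net and $\eta\in{\rm Pic}^0(C)$. Suppose that $H^0(F\otimes\eta)\ne0$ for every $F\in\D_y$. Then either $\eta$ is trivial, or $r=2$ and $\eta=K_C\otimes Q^{-1}|_C$.
\end{lemma}

\proof
We may assume $g\ge1$ and $\eta\ne0$, and we write line bundles additively. The divisor $\Theta\subset{\rm Pic}^{g-1}(C)$ is irreducible and is preserved by no nonzero translation. So a general $\xi_1\in\Theta$ has $\xi_1+\eta\notin\Theta$.

If $r\ge3$, choose $\xi_2,\dots,\xi_r$ of degree $g-1$ with sum $Q|_C-\xi_1$ and with all $\xi_i+\eta\notin\Theta$. Then $F=\bigoplus\xi_i$ contradicts the hypothesis. If $r=2$, take $\xi_2=Q|_C-\xi_1$. The hypothesis gives $\xi_2+\eta\in\Theta$. By Serre duality this means that $\xi_1+K_C-Q|_C-\eta\in\Theta$. Hence $\eta=K_C-Q|_C$. \qed

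\noindent
{\it Proof of Theorem \ref{T:theta}.}
A torsion line bundle $\eta$ on $S$ which is trivial on one smooth curve of the net is trivial. Indeed $H^1(\eta\otimes L^{-1})=0$ by Kodaira vanishing, so $\eta$ has a section.

By Serre duality the operation $F\mapsto F^\vee\otimes K_C$ preserves $h^0$. If $r=2$, it is the twist by $K_C\otimes Q^{-1}|_C$. So Lemma \ref{L:twist} shows that an element of $\Gamma_\D$ acts either as $E\mapsto E\otimes\eta$ or as $E\mapsto E^\vee\otimes K_S\otimes L\otimes\eta$, with $\eta$ trivial on the smooth curves of the net.

In the first case $\eta^r$ is trivial, and hence so is $\eta$. Two operations of the second kind differ by one of the first, so there is at most one. If $r=2$ and $Q=K_S\otimes L$, the two kinds coincide. Now apply Theorem \ref{T:main}. \qed

If $L$ is very ample and the net is general, a general curve of the net is a simply branched covering of its image line. Its monodromy group is the full symmetric group. So $\pi$ has no nontrivial automorphism unless $L^2=2$, as stated in the introduction. The hypersurface of jumping curves in $|L|$ determines its section by a net, so the conclusion of Theorem \ref{T:theta} holds for it as well.

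When the Barth map is birational onto its image and extends to a morphism on the compactified moduli space, the degree of the image is an intersection number. This is what happens for the L\"uroth hypersurface. We close with the counterpart for odd first Chern class.

Let $\overline M_n$ be the moduli space of stable sheaves of rank two on $\P^2$ with $c_1=-1$ and $c_2=n$. It is smooth and projective, of dimension $4n-4$. The determinant of the map
\[
H^1(E(-2))\otimes\O_{\P^5}(-1)\longrightarrow H^1(E)\otimes\O_{\P^5}
\]
defines the hypersurface of jumping conics, of degree $n-1$. It is not identically zero, because a stable bundle with $c_1=-1$ restricts to $\O_{\P^1}(-1)^2$ on a general conic \cite{He,Vi}. So we have a morphism $b:\overline M_n\to|\O_{\P^5}(n-1)|$. The line bundle $b^*\O(1)$ is the determinant bundle of a conic. Its top self-intersection is the Donaldson invariant of the plane evaluated on the class of a conic \cite{Dn,Li}. Theorem \ref{T:theta}, with $L=\O(2)$ and $Q=K_S\otimes L=\O(-1)$, gives the following.

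\begin{corollary}
For $n\gg0$ a general stable bundle of rank two on $\P^2$ with $c_1=-1$ and $c_2=n$ is determined by its jumping conics. The hypersurfaces of jumping conics form a variety of dimension $4n-4$, whose degree is the Donaldson invariant $\int_{\overline M_n}c_1(b^*\O(1))^{4n-4}$.
\end{corollary}

\end{document}
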